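\documentclass[a4paper,abstracton]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sep}{sep}
\newcommand{\eps}{\varepsilon}

\title{Distinguishing graphs with bounded degrees and finite motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Babai asked whether a connected graph of bounded degree has a distinguishing $2$-colouring as soon as every non-trivial automorphism moves sufficiently many vertices. We show that it does, for finite and infinite graphs alike. For maximum degree $\Delta$, the least number of moved vertices which guarantees this is exactly $2\lceil\log_2\Delta\rceil-1$ for almost all $\Delta$, and it is at most $2\lceil\log_2\Delta\rceil+1$ for all large $\Delta$. Both values occur infinitely often.
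\end{abstract}

\section{Introduction}

A vertex colouring of a graph $G$ is \emph{distinguishing} if no automorphism other than the identity preserves it. Following Albertson and Collins \cite{AC}, we write $D(G)$ for the least number of colours in such a colouring. The \emph{motion} of $G$ is the least number of vertices moved by a non-trivial automorphism, and is infinite if there is no such automorphism.

Tucker \cite{Tucker} conjectured that connected, locally finite graphs with infinite motion satisfy $D(G)\le2$. Lehner, Pil\'sniak and Stawiski proved this for maximum degree $\Delta\le5$ \cite{LPS1}, and later showed that $O(\sqrt\Delta\log\Delta)$ colours suffice for general $\Delta$ \cite{LPS2}. Babai \cite{Babai} proved the full conjecture, and Lehner \cite{Lehner} extended it to locally compact permutation groups.

All of these results need the motion to be infinite. For bounded degrees one may hope that finite motion is enough. The following question is due to Babai, see \cite{claw}, where it is stated with finitely many exceptions allowed for each degree.

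\begin{que}\label{que:babai}
Is there, for each $\Delta$, a number $m$ such that every connected graph with maximum degree at most $\Delta$ and motion at least $m$ satisfies $D(G)\le2$?
\end{que}

The answer is positive for $\Delta\le3$ \cite{cubic}, for claw-free graphs with $\Delta\le4$ \cite{claw}, and for trees, where motion $2\log_2\Delta$ suffices \cite{trees}. As far as we know, the general case was open for every $\Delta\ge4$. Our main theorem answers the question, with essentially the same bound as for trees. Throughout, $\log$ denotes the logarithm to base $2$.

\begin{thm}\label{thm:main}
There is $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$. If $G$ is a finite or infinite connected graph with maximum degree at most $\Delta$ and motion at least $m$, where $2^{\lceil m/2\rceil}\ge\Delta+(\log\Delta)^5$, then $D(G)\le2$.
\end{thm}

Let $f(\Delta)$ be the least $m$ as in Question \ref{que:babai}. This function is non-decreasing, so it is finite for every $\Delta$. In particular, infinite motion can be replaced by a fixed finite motion in the main theorem of \cite{LPS1}. Two simple examples show that Theorem \ref{thm:main} is sharp.

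\begin{cor}\label{cor:f}
For all large $\Delta$ we have $2\lceil\log\Delta\rceil-1\le f(\Delta)\le2\lceil\log\Delta\rceil+1$. The lower bound is attained whenever $\Delta+(\log\Delta)^5\le2^{\lceil\log\Delta\rceil}$, and the upper bound is attained when $\Delta$ is a power of $2$.
\end{cor}

We do not determine $f(\Delta)$ exactly when $\Delta$ is just below a power of $2$, or when $\Delta$ is small. Our $\Delta_0$ is enormous. The proof uses results of \cite{Babai,Lehner,Maroti}, and hence the classification of finite simple groups.

In Section \ref{sec:reduction} we make all orbits bounded while using up only a sparse random part of the graph. Section \ref{sec:bounded} finishes the colouring by a greedy rule, which is analysed through iterated commutators. The degree enters quantitatively only through families of many small interchangeable subgraphs, which are treated in Section \ref{sec:main}.

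Several ingredients are borrowed. Counting colourings by means of motion goes back to \cite{CNS,Gluck}. Colourings of blocks are used as colours in \cite{Gluck,Sabatini}, and diagonal alternating groups are treated in a related way in \cite{DHM}. Passing first to a solvable group, and marking one point in each orbit of an abelian subgroup, are ideas from \cite{Babai}. Step (S5) below is in the spirit of \cite{random}, and the use of commutators with small support is classical, going back to Jordan and Bochert.

\section{Preliminaries}

A $2$-colouring is identified with its set of black points. The motion of a permutation group is defined as for graphs. A \emph{regular orbit} is an orbit on subsets whose members have trivial stabilisers. For a group $L$ and a set $Y$, we write $L_Y$ and $L_{(Y)}$ for the setwise and pointwise stabilisers, and $L^Y$ for the group induced on $Y$ by $L_Y$. A \emph{block} is a finite subset of an orbit which has at least two elements and whose translates are equal or disjoint. A \emph{giant} is an alternating or symmetric group in its natural action. A group is \emph{quasiprimitive} if all of its non-trivial normal subgroups are transitive.

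Call a permutation group on a countable set \emph{proper} if it is closed under pointwise convergence and its point stabilisers have finite orbits. Stabilisers of non-empty finite sets are then compact. Properness is inherited by closed subgroups and by the action on an invariant family of disjoint finite sets. The automorphism group of a connected, locally finite graph is proper. Sections of compact groups are understood to be continuous.

\begin{thm}[{\cite[Theorem 1.3]{Babai}}]\label{thm:babai}
Let $\varphi$ be an epimorphism from a finite permutation group $P$ onto a non-abelian simple group $T$. Then $\varphi(P_X)\ne T$ for some subset $X$ of the domain.
\end{thm}

\begin{thm}[\cite{Lehner}]\label{thm:lehner}
A proper group with infinite motion has a distinguishing $2$-colouring.
\end{thm}

We use the following two observations repeatedly.
\begin{enumerate}[label=(O\arabic*)]
\item\label{o:random} Colour the points of a set $Z$ black independently with probability $1/2$, and fix the colours of all other points. A permutation which moves $t$ points of $Z$ preserves the colouring with probability at most $2^{-t/2}$.
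\item\label{o:onto} Let a compact group map continuously onto a finite non-abelian simple group $T$. If each of a family of closed normal subgroups maps onto $T$, then so does their intersection.
\end{enumerate}
For \ref{o:random}, consider each cycle separately. For \ref{o:onto}, use $[M,N]\le M\cap N$ and compactness.

A sum of independent indicators with mean $\mu$ is below $0.9\mu$ with probability at most $e^{-\mu/200}$, below $\mu/2$ with probability at most $e^{-\mu/8}$, and above $2\mu$ with probability at most $e^{-\mu/3}$. The next statement follows from the Local Lemma with weights $\Pr(A)e^{\gamma|A|}$ and compactness, see \cite{AS}.

\begin{lem}\label{lem:lll}
Consider countably many independent variables with finite ranges, and events $A$, each determined by a finite number $|A|$ of them. Let $0<\gamma\le1/2$. Suppose that for each variable, the sum of $\Pr(A)e^{\gamma|A|}$ over the events involving it is at most $\gamma/2$. Then some outcome avoids all the events.
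\end{lem}

For $0<c\le10^{-4}$, call a permutation group $P$ of degree $n$ \emph{$c$-tame} if
\[
\sum_{g\in P\setminus\{1\}}e^{-c|\supp g|}\le c .
\]
Such a group has a regular orbit by \ref{o:random}, and satisfies $|P|\le2e^{cn}$.

\begin{lem}\label{lem:tame}
There is an absolute constant $\kappa\ge2$ such that every quasiprimitive group $P$ of degree $n\ge c^{-\kappa}$ is a giant or is $c$-tame.
\end{lem}

\begin{proof}
Assume that $P$ is not a giant. If $P$ is doubly transitive, then its motion is at least $n/8$ by Bochert's theorem \cite[Theorem 5.4A]{DM}, and $|P|<50n^{\sqrt n}$ by \cite{Maroti}. This suffices.

Let $P$ be primitive but not doubly transitive. By \cite{Babai81}, any two points lie in different orbits of $P_w$ for at least $(\sqrt n-1)/2$ points $w$. In particular, the motion is at least $(\sqrt n-1)/2$. Put each point into a set $W$ with probability $\rho=10\ln n/\sqrt n$. With probability at least $3/4$, every pair is separated by some $w\in W$, and then $P_{(W)}=1$. An element moving $t$ points moves at most $4\rho t$ points of $W$ with probability at least $3/4$. So for some $W$ with $P_{(W)}=1$, this holds for half of the elements which move $t$ points. These elements are determined by their action on $W$. Hence at most $2(n^2+1)^{4\rho t}\le2e^{ct/2}$ elements move $t$ points, and we sum over $t$.

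Finally, let $P$ be imprimitive. It acts faithfully and primitively on a system of $k$ blocks of some size $h\ge2$. If $k\le h+1$, then $h\ge\sqrt n-1$ and the sum is at most $\sum_{j\ge2}(ke^{-ch})^j\le c$. Otherwise $k>\sqrt n$. The action on the blocks is then not a giant, because $A_{k-1}$ would act transitively on $h<k-1$ points. So the primitive case applies after doubling $\kappa$.
\end{proof}

\begin{lem}\label{lem:pin}
Let $d\ge10^{4\kappa}$, and let $L$ be a proper group whose point stabilisers have no section $A_{d+1}$. Then $L$ has a distinguishing $(d+2)$-colouring.
\end{lem}

\begin{proof}
Give one point a colour of its own. It suffices to distinguish each of the finite orbits of its stabiliser with $d+1$ colours. By Lemma \ref{lem:tame}, the group induced on a minimal block has a distinguishing colouring with exactly $j$ colours for some $2\le j\le d$. So it has at least $\binom{d+1}{j}\ge d+1$ inequivalent distinguishing $(d+1)$-colourings. Use these as colours for the action on the blocks, and apply induction.
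\end{proof}

Let $Y$ be a finite set whose translates under $L$ are equal or disjoint. For each translate $Y'$ choose $t_{Y'}\in L$ with $t_{Y'}Y=Y'$. The \emph{frame subgroup} consists of those $g\in L$ for which $t_{gY'}^{-1}gt_{Y'}\in L_{(Y)}$ for all $Y'$. In this subgroup, the stabiliser of $Y'$ fixes $Y'$ pointwise. Choose one \emph{representative} from each regular orbit of $L^Y$, and give it a label. Suppose that two sets meet every $Y'$ in the image of a representative under $t_{Y'}$. Then any element of $L$ mapping one set to the other lies in the frame subgroup and respects the labels.

\begin{lem}\label{lem:code}
Let $P$ be a permutation group of degree $n\ge20$, and let $w\le n$. Suppose we are given at most $4^n$ families $\mathcal G$, each consisting of at least $n^22^w|P|$ sets with trivial stabiliser. Then representatives and labels in $\{0,1\}^w$ can be chosen so that every $\mathcal G$ contains at least $|\mathcal G|/(2^{w+1}|P|)$ representatives with each label.
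\end{lem}

\begin{proof}
Choose them uniformly and independently for each regular orbit. The probability of failure is at most $8^ne^{-n^2/8}<1$.
\end{proof}

\section{Reduction to bounded orbits}\label{sec:reduction}

Let $b$ be a sufficiently large integer and let $\eps=1/(64b^2)$. Choose a prime $p$ with $(10^4/\eps)^\kappa\le p\le2(10^4/\eps)^\kappa$, and note that $\log p=O(\log b)$. Let $a=\lceil\log p\rceil$ and $q=2^{2a+1}$, and choose an integer $Q$ with $q(1+(qb)!)\le\eps Q$. Put
\[
B_0=bQp,\quad B=B_0!,\quad \delta=\frac{\eps}{100B_0},\quad C_1=bpB_0^2,\quad C_2=\frac{10^6B_0}{\eps}.
\]
We always assume that $m$ is sufficiently large in terms of $b$, and we write
\[
s=(1+C_1)C_2m .
\]

A \emph{system of cells} is a family of disjoint sets of size at most $B$, called \emph{cells}, each partitioned into \emph{atoms} of size at least $2$. Each cell is of one of three types. \emph{Small} cells have fewer than $Q$ atoms and \emph{large} cells have at least $Q$ atoms, and in both cases the atoms have size at most $b$. An \emph{inert} cell consists of one atom. A \emph{selection} picks at most one atom in each small cell, exactly $q$ atoms in each large cell, and none in inert cells. A \emph{demand} is a finite set $D$ of small cells. It is \emph{met} if at least $0.9\eps|D|$ of its cells contain a selected atom.

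In the \emph{random selection}, cells are treated independently. A small cell receives a uniformly chosen atom with probability $\eps$, and a large cell receives a uniformly chosen set of $q$ atoms. A demand $D$ then fails with probability at most $e^{-\eps|D|/200}$.

Given disjoint non-empty sets $R_1,\dots,R_n$, a cycle on the indices is \emph{realised} by a permutation which permutes the corresponding sets accordingly and fixes all points outside of them.

\begin{prop}\label{prop:reduction}
Let $\Gamma$ be a proper group on $V$ with motion at least $m$. Assume that
\begin{enumerate}[label=(\roman*)]
\item\label{h:alt} no point stabiliser has a section $A_n$ with $n>2^{m-1}$, and
\item\label{h:fan} there is no family of at least $s^6$ disjoint non-empty sets of size at most $s$ on which every $p$-cycle is realised in $\Gamma$.
\end{enumerate}
Then there are a system of cells, a closed subgroup $L\le\Gamma$ and a family of demands with the following properties. Here $W$ denotes the set of points outside the cells.
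\begin{enumerate}[label=(\alph*)]
\item $L$ fixes every cell, permutes its atoms, and fixes $W$ pointwise.
\item\label{c:demand} Every cell $x$ satisfies $\sum_{D\ni x}e^{-\eps|D|/400}\le\eps/1600$.
\item\label{c:valid} For each selection meeting all demands there are a set $M$ of selected atoms and a non-empty family $\mathcal Y$ of subsets of $W$ as follows. Call $X\subseteq V$ \emph{valid} if $X\cap W\in\mathcal Y$ and the atoms contained in $X$ are exactly those in $M$. Then every element of $\Gamma$ which maps a valid set to a valid set lies in $L$. If $V$ is finite, then $|\mathcal Y|\ge2^{0.65|W|}$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct $L$, the cells and the demands by a process which does not depend on the selection.

\medskip\noindent\emph{States.}
A state consists of a closed subgroup $L$ and an $L$-invariant family $\Pi$ of disjoint finite sets, called \emph{parts}. Initially $L=\Gamma$ and all parts are singletons. Cells and singletons are called \emph{units}. A part is either \emph{light}, meaning a singleton or a small cell, or it is a \emph{heavy} union of units. Points outside the parts either lie in \emph{finished} units or are \emph{dropped}. A light part is \emph{available} if it is a singleton or contains a selected atom. It is \emph{marked} if it is a black singleton or contains an entirely black atom. With $\beta(t)=\delta(t+\sqrt t)+2a$, we maintain the following properties.

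\begin{enumerate}[label=(I\arabic*)]
\item\label{i:units} $L$ permutes the units and the atoms, and fixes each finished unit. The stabiliser of a part fixes each unit in it. Every cell $x$ has at most $B_0$ points, and $p$ does not divide $|L^x|$.
\item\label{i:weight} Every heavy part $\pi$ has a \emph{weight} $w(\pi)\ge\min\{m,\beta(|\pi|)\}$, constant on orbits. It also has a \emph{reading} in $\{0,1\}^{w(\pi)}$, which is an $L$-equivariant function of the black atoms and black singletons in $\pi$.
\item\label{i:drop} Every dropped point is assigned to a cell $x$ and is fixed by $L_{(x)}$. At most $C_1$ points are assigned to any cell.
\end{enumerate}

Let $d=2^{m-1}+p$. By \ref{h:alt} and \ref{i:units}, the stabiliser of a part has no section $A_{d+1}$.

Each step merges or removes parts, and may impose a \emph{condition} on the colouring. It replaces $L$ by a closed subgroup which contains the kernel of $L$ on $\Pi$. In each case, an element of the old group which maps one colouring satisfying all conditions so far to another one lies in the new group.

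Set $(\eps',\nu)=(1,b)$ for singletons and $(\eps',\nu)=(\eps,p)$ for small cells. For $n\ge\nu$ we have $n\ge(10^4/\eps')^\kappa$, and since $b$ is large,
\begin{equation}\label{eq:large}
\eps'n/\log(np)\quad\text{exceeds any absolute constant that we need.}
\end{equation}
For instance, $\lfloor\eps'n/20\rfloor\ge\beta(nB_0)$.

\medskip\noindent\emph{Steps.}
Blocks and orbits refer to the action of $L$ on $\Pi$. Heavy parts are merged only if their weights are below $m$. To \emph{prescribe} bits means to require given values for them in the readings and to pass to the stabiliser of these values. When heavy parts are merged, their unprescribed bits are concatenated in an order invariant under the new group. Demands are made only for small cells.

\begin{enumerate}[label=(S\arabic*),wide,itemsep=4pt]
\item\label{s:merge} \emph{$Y$ is a block of fewer than $\nu$ light parts.} Merge each translate of $Y$ into a cell, which is a single atom if $Y$ consists of singletons. If the new cells are large, they become heavy with weight $2a+1$. Their reading is the number of black atoms, which is required to be less than $q$.

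\item\label{s:frame} \emph{$Y$ is a set of $n\ge\nu$ light parts of one kind, its translates are equal or disjoint, and $L^Y$ is $(\eps'/10^4)$-tame.} The demands are $Y$, the supports of the non-trivial elements of $L^Y$, and their translates. Consider any $Z\subseteq Y$ containing at least $0.9\eps'|D|$ members of each of these sets $D\subseteq Y$. By \ref{o:random} and tameness, at least $2^{0.9\eps'n-1}$ subsets of $Z$ have trivial stabiliser. Let $w=\lfloor\eps'n/20\rfloor$. By Lemma \ref{lem:code}, we can choose representatives and labels so that every such $Z$ contains at least $2^{0.65\eps'n}$ representatives with each label. Pass to the frame subgroup and merge each translate $Y'$ into a heavy part of weight $w$. The condition is that the marked parts of $Y'$ form the image of a representative under $t_{Y'}$. Its label is the reading.

\item\label{s:heavy} \emph{$Y$ is a block of heavy parts, and $|Y|<p$ or $L^Y$ is $10^{-4}$-tame.} Prescribe the first $a$ bits of each part so that they distinguish every translate of $Y$, and merge each translate. Property \ref{i:weight} persists because $n(\beta(t)-a)\ge\beta(nt)$ for $n\ge2$.

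\item\label{s:pin} \emph{An orbit consists of heavy parts of weight at least $m$.} As $2^m\ge d+2$, Lemma \ref{lem:pin} lets us prescribe the readings so that the new group fixes all these parts. Their units are finished.

\item\label{s:free} \emph{An infinite orbit $O$ of small cells contains no block.} For distinct $x,x'\in O$, let $\sep(x,x')$ be the set of $y\in O$ such that $(x,y)$ and $(x',y)$ lie in different orbits. This set is infinite. Indeed, the translates of $\{x,x'\}$ form a locally finite graph on $O$. Its components are infinite, since otherwise they would be blocks, and a geodesic ray $y_0y_1\dots$ lies in $\sep(y_0,y_1)$. As demands, take disjoint sets of size $p$, infinitely many in each $\sep(x,x')$.

Given the selection, treat the pairs $x,x'$ in turn. Pick an available $y\in\sep(x,x')$ which is still undecided, and let $\Lambda$ be the orbit of $(x,y)$. The sets $\{z:(x,z)\in\Lambda\}$ and $\{z:(x',z)\in\Lambda\}$ are finite, and only the first contains $y$. Decide their remaining cells so that they contain different numbers of marked cells. The condition is that $O$ is marked in this way. Pass to the kernel on $O$, whose cells are then finished.
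\end{enumerate}

For the remaining steps, let $N$ be a normal subgroup of $L^\Pi$ with finite orbits, which is the restricted direct product of the conjugates of a subgroup $T\cong A_n$ with $n\ge b$. Suppose that in each $L$-orbit moved by $N$ we are given a block system, each block of which is a natural orbit of a factor of $N$. This factor is unique, and the block is called one of its \emph{columns}. The parts in the columns of $T$ fall into $n$ \emph{rows}, according to their stabilisers in $T$. Whatever is done for $T$ is done for all of its conjugates.

\begin{enumerate}[resume*]
\item\label{s:thick} \emph{An orbit of light parts contains at least $n^2$ columns of $T$, and $n\ge\nu$.} Number the rows from $1$ to $n$, and pass to the subgroup which preserves the numbers on this orbit. Choose $J=O(\log n)$ sets $I_1,\dots,I_J\subseteq\{1,\dots,n\}$ of size at least $0.8n$ which separate all pairs. The demands are the sets $I_j$ within each column, and one set of $n^2$ cells in each row.

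Let $\sigma=\lfloor\eps'n/3\rfloor$ and $w=\lfloor\eps'n/20\rfloor$. Suppose $z\in Z\subseteq\{1,\dots,n\}$, $|Z|\ge0.72\eps'n$ and $j\le J$. Then at least $2^{0.71\eps'n}$ subsets of $Z$ contain $z$ and have size $\sigma+j$. By Lemma \ref{lem:code} for the trivial group, we can label all subsets so that each of these families contains at least $2^{0.65\eps'n}$ sets with each label. Every column becomes a heavy part of weight $w$, and its reading is the label of its marked set.

The condition is that each column has $\sigma+j$ marked parts for some $j$, and that the marked sets of those columns of $T$ with $\sigma+j$ marks have union $I_j$. This determines the row numbers. It is also compatible with arbitrary readings. Indeed, each row has at least $nJ$ available parts, so for every $j$ and $i\in I_j$ we can reserve a separate column whose part in row $i$ is available. There we mark $\sigma+j$ available parts within $I_j$, including that one. All other columns use $j=1$.

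\item\label{s:hthick} \emph{An orbit of heavy parts contains at least $n$ columns of $T$.} Prescribe the first bits so that row $i$ contains exactly $i$ ones, and merge each column. Property \ref{i:weight} persists as in \ref{s:heavy}.

\item\label{s:hthin} \emph{In finitely many orbits of heavy parts, each containing fewer than $n$ columns of $T$, a row has $t$ points altogether, where $3t\ge m/(p(1+C_1))$ and $3t\ge C_2\log n$.} Prescribe the first bits so that columns of $T$ in the same orbit contain different numbers of ones. The stabiliser of $T$ now fixes each of these columns. Prescribe $\lceil\log n\rceil$ further bits in each row, in the same positions, to number the rows. Then merge all these columns into one part. Its weight is at least $n(\beta(t)-1-\lceil\log n\rceil)$. This is at least $n$, which suffices if $n\ge m$. If $n<m$, then $\delta\sqrt t\ge2\lceil\log n\rceil$, and the weight is at least $\beta(nt)$.

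\item\label{s:drop} \emph{We have $n<p$. The only parts moved by $T$ are those in its columns, and these are singletons. There are fewer than $b$ columns of $T$, at most one in each orbit.} Drop all points moved by $N$.
\end{enumerate}

We verify \ref{i:drop} for the last step. Let $H$ be the preimage of $T$ in $L$. It is compact and fixes every cell. Suppose that $H_{(x)}$ maps onto $T$ for every cell $x$. By \ref{o:onto}, some non-trivial element of $H$ fixes all cells pointwise, and hence fixes all previously dropped points. It moves fewer than $bp<m$ points, which is impossible. So $H_{(x)}$ acts trivially on $\Pi$ for some cell $x$.

Let $h\in L_{(x)}$ and $g\in H$. Then $u=g^{-1}hgh^{-1}$ lies in $L_{(x)}$ and acts on $\Pi$ as an element of $N$. Thus $[H,u]\le H_{(x)}$, so $u$ centralises $T$. Since this holds for all $g\in H$, the element $h$ normalises $T$ and then centralises it. Therefore $L_{(x)}$ fixes the columns of $T$ pointwise, and we assign their fewer than $bp$ points to $x$.

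To bound the number of assignments, add the groups $H$ for the conjugates of $T$ one at a time to the kernel of $L$ on $\Pi$. Since kernels only grow, this gives an increasing chain of groups throughout the process. The group preceding $H$ centralises $T$, and so does $L_{(x)}$. Hence adding $H$ strictly enlarges the group induced on $x$, and on any later cell containing $x$. Such a chain has length at most $B_0^2$, which proves \ref{i:drop}.

\medskip\noindent\emph{The final state.}
Apply steps for as long as possible, intersecting the groups at limit ordinals. Parts are merged only while they have at most $\max\{B_0,m/\delta\}$ points, so each point is involved in finitely many steps. Thus the limit states are well defined and the process stops.

In the final state, all weights are below $m$ by \ref{s:pin}. By \ref{s:merge} and \ref{s:heavy}, every block has at least $b$ parts, and at least $p$ parts unless these are singletons. By Lemma \ref{lem:tame}, \ref{s:frame} and \ref{s:heavy}, every quasiprimitive group induced on a block is a giant. By \ref{s:free}, every non-trivial orbit of small cells has a system of minimal blocks. Choose one such system in each of these orbits, and make its blocks demands. Let $\Pi'$ consist of these blocks and all singletons and heavy parts in $\Pi$.

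\medskip\noindent\textbf{Claim.} \emph{An element of $L$ which moves only finitely many members of $\Pi'$ fixes every part.}
\medskip

Suppose not. We first find a normal subgroup $N\ne1$ of $L^\Pi$ with finite orbits which is abelian, or is the restricted direct product of the conjugates of a finite non-abelian simple group $T$.

If the kernel $K$ of $L^\Pi$ on $\Pi'$ is non-trivial, then it induces a giant or the trivial group on each chosen block. The elements of $K$ which are even on every block form a closed subdirect product of alternating groups. By Scott's lemma \cite{Scott}, this is a product of diagonal subgroups, and we take one of them as $T$.

Otherwise, let $\Phi$ be the normal closure in $L^\Pi$ of a non-trivial element with finite support in $\Pi'$. By properness, each member of $\Pi'$ is moved by finitely many conjugates of this element, so their Schreier graph is locally finite. Suppose it had an infinite component. Deleting the edges of the generators which move a given member would leave an infinite component, giving the stabiliser of that member an infinite orbit. So $\Phi$ has finite orbits. Its elements have finite supports, so it has a finite minimal normal subgroup. Let $N$ be generated by the $L$-conjugates of this subgroup.

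The group $N$ is not abelian, since a minimal block inside an $N$-orbit carries a giant. Next we find columns. In any $L$-orbit moved by $N$, take a block $Y$ which is minimal among the blocks that are orbits of a product of factors of $N$. The factors fixing $Y$ induce a transitive normal subgroup of $L^Y$. Let $N_0$ be a minimal normal subgroup of $L^Y$ contained in it. Then $N_0$ is induced by a product of factors, so it is transitive by the choice of $Y$. A non-trivial intransitive normal subgroup of $L^Y$ would centralise $N_0$ and so be semiregular. A minimal block inside one of its orbits would then carry a group with a regular normal subgroup, which is not a giant. Hence $L^Y$ is quasiprimitive, and so it is a giant. Thus $T\cong A_n$, and the translates of $Y$ serve as columns.

We observe that $T$ has fewer than $k_0=4\cdot10^4\ln n/\eps'$ columns consisting of light parts of any one kind. Otherwise, as \ref{s:thick} does not apply and $k_0\le n$ by \eqref{eq:large}, some orbits together contain $k$ such columns with $k_0\le k\le2n^2$. The union $Y$ of these columns has equal or disjoint translates, and $L^Y\le S_n\times S_k$. An element moving $i$ rows and $j$ columns moves at least $(ik+jn)/2$ parts. With $c=\eps'/10^4$, the sum defining tameness is therefore at most
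\[
\sum_{i\ge0}(ne^{-ck/2})^i\sum_{j\ge0}(ke^{-cn/2})^j-1\le(1-c/4)^{-2}-1\le c ,
\]
so \ref{s:frame} applies, a contradiction.

If some $N$-orbit contains several columns, then they all belong to one factor and another factor permutes them non-trivially. So there are at least $n$ of them, which contradicts the observation or \ref{s:hthick}. Hence $T$ moves only the parts in its columns. If $n<p$, these parts are singletons and there are fewer than $k_0\le b$ columns. By \ref{s:merge} at most one of them lies in each orbit, because a row meets an orbit in a block or in a single part. Then \ref{s:drop} applies. So $n\ge p$.

Let $t\le\infty$ be the number of points in a row. A \emph{lift} is an element of $L$ which acts on $\Pi$ as a $p$-cycle of $T$, and which fixes pointwise every cell that it fixes. Every $p$-cycle has a lift. Indeed, take a preimage in a Sylow pro-$p$ subgroup of the compact preimage of $T$, and use \ref{i:units}. By \ref{i:drop}, a lift moves at most $p(1+C_1)t$ points, so $t\ge m/(p(1+C_1))$. Suppose that $t\ge C_2\log n$. Singletons, small cells or heavy parts account for at least a third of a row. The first two cases contradict the observation, and in the third \ref{s:hthick} or \ref{s:hthin} applies.

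Hence $t<C_2\log n$. As $n\le d+1\le2^m$, this gives $t<C_2m$. It also shows that $n$ is exponential in $m$, so $n\ge s^6$. Let $R_i$ consist of the points of row $i$, together with those dropped points which are moved by some lift and are fixed by $L_{(x)}$ for some cell $x$ in row $i$.

These sets are disjoint. To see this, let a dropped point $u\in R_i\cap R_j$ with $i\ne j$ be moved by a lift $g$, and let $L_{(x)}$ fix $u$, where $x$ is in row $i$. Take a lift $h$ which fixes row $j$ and sends row $i$ to a row fixed by $g$. Then $hu=u$, so $L_{(hx)}$ fixes $u$. But $g\in L_{(hx)}$, a contradiction.

If a lift moves a dropped point, then it moves the cell to which that point is assigned. Consequently $|R_i|\le(1+C_1)t\le s$, and the lifts realise all $p$-cycles on $R_1,\dots,R_n$. This contradicts \ref{h:fan} and proves the claim.

\medskip\noindent\emph{Conclusion.}
If $L$ acts non-trivially on $\Pi$, then by the claim Theorem \ref{thm:lehner} gives a distinguishing $2$-colouring of $\Pi'$. As a last condition, we require it to be expressed by the colours of the singletons, the first bits of the heavy parts, and the presence of a marked cell in the chosen blocks. Now replace $L$ by its kernel on $\Pi$, so that it fixes all units. By \ref{i:drop}, its orbits on dropped points have size at most $B_0!$. The non-trivial ones become inert cells.

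A small cell receives demands from at most one step, or from the final state. So \ref{c:demand} follows from tameness and \eqref{eq:large}. For \ref{c:valid}, fix a selection meeting all demands. Each bit in the reading of a part created in \ref{s:merge}, \ref{s:frame} or \ref{s:thick} is prescribed at most once later on. Set all other bits to $0$. These readings, and the markings required in \ref{s:free} and in the last condition, concern disjoint sets of units. Each can be produced using only singletons and selected atoms. Fix one choice $M$ of atoms, and let $\mathcal Y$ consist of all suitable colourings of $W$. Valid sets satisfy all conditions, so \ref{c:valid} follows by induction along the process.

If $V$ is finite, there is no last condition. Every set of $n$ singletons merged in \ref{s:frame} or \ref{s:thick} can then be coloured in at least $2^{0.65n}$ ways, independently of the others, and the remaining points of $W$ are unconstrained.
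\end{proof}

\section{Groups with bounded orbits}\label{sec:bounded}

In the next two lemmas, $L$ is a closed group which fixes each cell of a system of cells, permutes its atoms, and fixes all other points. In particular, $L$ is compact. Let $E$ be an $L$-invariant union of atoms, and write $x^\circ=x\setminus E$. An element is \emph{active} on a cell $x$ if it moves a point of $x^\circ$. A subset of $x^\circ$ is \emph{sparse} if it contains no atom.

\begin{lem}\label{lem:tasks}
There is a family of \emph{tasks}, each consisting of a set of cells with a prescribed sparse subset of each, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item For each task, some non-trivial element of $L$ is active only on cells of that task.
\item Each cell belongs to at most $B^2B!$ tasks.
\item If at least one cell of every task is coloured as prescribed, then the stabiliser of these colourings is solvable of derived length at most $B^2$.
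\end{enumerate}
\end{lem}

\begin{proof}
Take a composition series $L=H_0>H_1>\dots$ of open subgroups with trivial intersection. Let $\varphi\colon H=H_i\to T=H_i/H_{i+1}$ be a non-abelian factor. Let $H_{[x]}$ be the subgroup of $H$ fixing every atom in $x^\circ$. Say that $x$ \emph{sees} $T$ if $\varphi$ is trivial on $H_{[x]}$, or on $H_{(y)}$ for some atom $y\subseteq x^\circ$.

Suppose that $x$ does not see $T$. Then $H_{[x]}$ maps onto $T$. It normalises each $H_{(y)}$, so $H_{(y)}$ and $[H_{(y)},H_{[x]}]\le H_{(y)}\cap H_{[x]}$ map onto $T$ as well. By \ref{o:onto}, so does $H_{(x^\circ)}$, and so does the intersection of these groups over all such $x$. Thus some non-trivial element is active only on cells which see $T$.

If $x$ sees $T$, then it has a sparse subset whose stabiliser in $H$ has proper image in $T$. In the first case of the definition, apply Theorem \ref{thm:babai} to the action on atoms, and take one point from each atom of the resulting set. In the second case, take one point of $y$ if $\varphi(H_y)\ne T$. Otherwise apply Theorem \ref{thm:babai} to $H^y$, which gives a non-empty proper subset of $y$.

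Proper subgroups of $T$ have trivial core. So for each $\tau\in T\setminus\{1\}$ we can translate this set so that the image of its stabiliser avoids $\tau$. These sets, for all cells seeing $T$, form the task for $(T,\tau)$.

If $x$ sees $T$, then $|T|\le B!$ and $H_i$, $H_{i+1}$ induce different groups on $x^\circ$. This happens for at most $B^2$ indices $i$, which gives (b). The stabiliser in (c) meets every non-abelian factor trivially. Hence it induces a solvable group, of derived length at most $B^2$, on every cell.
\end{proof}

\begin{lem}\label{lem:greedy}
Suppose that $L$ is solvable of derived length at most $r$, and that every non-trivial element is active on more than $r$ cells. Then there are sparse subsets of the cells whose union has trivial stabiliser.
\end{lem}

\begin{proof}
We colour the cells one at a time. When $x$ is reached, let $P_t$ be the group induced on $x^\circ$ by those elements of the derived subgroup $L^{(t)}$ which preserve the colours of all earlier cells. Since $P_0\ge P_1\ge\dots$, the centres of these groups generate an abelian group $A$. Colour one point of each non-trivial $A$-orbit black. Then only the identity of $A$ preserves the colouring of $x^\circ$.

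We can make this set sparse. Consider the union of an $A$-orbit of atoms. If it is one atom, then at most half of its points are chosen. If it is one orbit of points, then only one point is chosen. Otherwise choose two of the points in different atoms, and note that their orbits both meet every atom of the union.

The rule has the following consequence.
\begin{itemize}
\item[$(*)$] Let $g\in L^{(t)}$ be active on $x$ and preserve the colours of $x$ and of all earlier cells. Then some $g'\in L^{(t+1)}$ is active on $x$, preserves the colours of all earlier cells, and is active only where $g$ is.
\end{itemize}
Indeed, $g$ does not induce a central element of $P_t$, so a suitable commutator $g'=[g,h]$ will do.

It remains to choose the order. Suppose that a finite set $F$ of cells has been coloured, and let $F_0\supseteq F$ be finite. It suffices to colour finitely many further cells so that no element preserving the colours is active on $F_0$, because we can then repeat this with sets $F_0$ that exhaust all cells.

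By compactness there are finite sets $F_0\subseteq F_1\subseteq\dots\subseteq F_{r+1}$ such that an element active on a cell of $F_i$ is active on more than $r$ cells of $F_{i+1}$. Colour them from the outside in: first $F_{r+1}\setminus F_r$, then $F_r\setminus F_{r-1}$, and so on, ending with $F_0\setminus F$. For $x\in F_r$ put $U(x)=F_{i+1}$, where $i$ is least with $x\in F_i$. Note that if $x\in F_j$ with $1\le j\le r$, then all cells of $U(x)$ which come after $x$ lie in $F_j$. This is clear both for $x\in F$ and for $x\notin F$.

Suppose that $g_0$ preserves the colours and is active on $F_0$. Let $x_1$ be the last cell of $F_1$ on which it is active, and obtain $g_1$ from $(*)$. Inductively, we have $x_t\in F_t$ and $g_t\in L^{(t)}$ with the following properties. The element $g_t$ is active on $x_t$ and preserves the colours before $x_t$. Among the cells of $U(x_t)$ from $x_t$ onwards, it is active at most on $x_1,\dots,x_t$.

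If $t<r$, then $g_t$ is active on a cell of $U(x_t)$ before $x_t$. Let $x_{t+1}$ be the last such cell and apply $(*)$ there. By the note above, the properties persist. We end with $1\ne g_r\in L^{(r)}$, a contradiction.
\end{proof}

When the motion is linear in the degree, these tools give many distinguishing colourings.

\begin{lem}\label{lem:count}
For every $C\ge1$ and all sufficiently large $m$, every non-trivial permutation group of degree $k\le Cm$ and motion at least $m$ has at least $2^{0.6m}$ regular orbits.
\end{lem}

\begin{proof}
Choose $b\ge5C$ large and apply Proposition \ref{prop:reduction}, whose hypotheses hold because $k\le Cm$. By Lemma \ref{lem:lll} with $\gamma=\eps/400$, some selection meets all demands and selects atoms in at most $2\eps k$ small cells. Here we use that the last requirement fails with probability at most $e^{-\eps k/3}$. The atoms in $M$ then cover at most $3b\eps k\le m/100$ points.

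Let $S$ be a maximal union of cells with at most $0.9m$ points. Apply Lemma \ref{lem:tasks} to the stabiliser of $M$ in $L$, with $E=S\cup\bigcup M$. Every task has at least $0.09m/B$ cells, so the number of tasks is bounded independently of $m$. Choose a different cell from each task, colour it as prescribed and add it to $E$. Then Lemma \ref{lem:greedy} applies to the stabiliser of these colourings, with $r=B^2$.

Colour the atoms of $M$ black, and colour $W$ by any member of $\mathcal Y$. Colour each other atom in $S$ in any way that is not entirely black. All resulting sets are valid. An element mapping one of them to another lies in $L$, and preserves $M$ and the colours in the cells outside $S$. So it is trivial, and the sets lie in distinct regular orbits.

An atom of size $j\ge2$ has $2^j-1\ge2^{0.79j}$ allowed colourings. If $S$ contains all cells, we obtain at least $2^{0.65(k-m/100)}$ sets, and $k\ge m$. Otherwise we obtain at least $2^{0.79(0.89m-B)}$ sets.
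\end{proof}

\section{Proof of the main result}\label{sec:main}

From now on $b$ is a fixed, sufficiently large absolute constant. Let $G$ be as in Theorem \ref{thm:main} and let $\Gamma=\Aut G$. We may take $m$ to be the least integer satisfying the hypothesis. Then $m$ is large and $s=O(\log\Delta)$. The pointwise stabiliser of a ball acts on the next sphere within a product of symmetric groups of degree at most $\Delta$. So vertex stabilisers have no section $A_n$ with $n>\Delta$, and $\Delta\le2^{m-1}$.

Our first aim is to secure hypothesis \ref{h:fan} of Proposition \ref{prop:reduction}. A \emph{fan} is a family of at least $ks^5$ disjoint sets of the same size $k$, where $1\le k\le s$, on which every transposition is realised by an involution in $\Gamma$. Members of fans are called \emph{branches}, and these involutions are called \emph{swaps}.

\begin{lem}\label{lem:swap}
Let $j\ge3$ and $n\ge2j$. If all $j$-cycles on $R_1,\dots,R_n$ are realised in $\Gamma$, then all transpositions are realised by involutions in $\Gamma$.
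\end{lem}

\begin{proof}
Let $g$ realise a cycle with $gR_1=R_2$. Let $\tau$ act as $g$ on $R_1$, as $g^{-1}$ on $R_2$, and trivially elsewhere. Take $h$ realising a cycle which meets that of $g$ only in the index $2$. Then $(hgh^{-1})^{-1}gh$ agrees with $\tau$ on $R_1\cup R_2$, so $\tau$ preserves the edges inside this set.

Now let $u\in R_1$ and $v\notin R_1\cup R_2$. Some automorphism fixes $R_1\cup R_2$ pointwise and sends $v$ to a vertex fixed by $g$. Hence $v$ is adjacent to both or neither of $u$ and $gu$.
\end{proof}

\begin{lem}\label{lem:fans}
Let $U$ be the union of all inclusion-minimal branches. There is a $2$-colouring of $U$ whose stabiliser in $\Gamma$ fixes $U$ pointwise.
\end{lem}

\begin{proof}
Minimal branches are pairwise disjoint. Otherwise there are minimal branches $R,R'$ with $\emptyset\ne I=R\cap R'\ne R$. Let $\sigma$ swap $R'$ with a branch disjoint from $R$. All but at most $2s$ of the other branches in a fan containing $R$ avoid $\supp\sigma$. Let $\tau_j$ swap $R$ with these. Then $\tau_j\sigma\tau_j\sigma$ realises a $3$-cycle on $I,\sigma I,\tau_jI$. By conjugation, all $3$-cycles on the family consisting of $I$, $\sigma I$ and all $\tau_jI$ are realised. This family has at least $(|R|-1)s^5$ members, so it is a fan by Lemma \ref{lem:swap}. This contradicts the minimality of $R$.

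Call two minimal branches equivalent if they are equal or are exchanged by an involution in $\Gamma$ fixing all other vertices. This is a $\Gamma$-invariant equivalence relation. Let $R_1,\dots,R_n$ be a class, let $Y$ be its union, and let $k=|R_1|$. Then $n\ge s^5$ and $2k\ge m$. Some vertex outside $R_1$ has a neighbour in $R_1$. It then has a neighbour in every $R_i$ not containing it, so $n\le\Delta+1$.

We show that $\Gamma^Y$ has at least $2^m$ regular orbits. Let $H=\Gamma^{R_1}$, and let $H_0\trianglelefteq H$ be induced by the automorphisms supported in $R_1$. Identify each $R_i$ with $R_1$ by a swap. These swaps generate a group $S_n$ which just permutes the indices. An element $g\in\Gamma_Y$ acts by a permutation of the indices together with elements $h_1,\dots,h_n\in H$.

These elements are congruent modulo $H_0$. Indeed, we may assume that $g$ fixes the indices. Its commutator with the swap $(1\,i)$ is supported in $R_1\cup R_i$ and acts as $h_1^{-1}h_i$ on $R_1$. Conjugating by a swap $(i\,l)$ gives an automorphism with the same action on $R_1$, supported in $R_1\cup R_l$. Together they show that $h_1^{-1}h_i$, extended by the identity, preserves all edges.

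Let $\mathcal S$ be the set of regular orbits of $H_0$ on subsets of $R_1$. We claim that
\begin{equation}\label{eq:types}
|\mathcal S|\ge n+4s^4,\quad\text{and each } h\in H\setminus H_0\text{ moves at least $s^5$ members of }\mathcal S.
\end{equation}
If $H_0=1$, then $|\mathcal S|=2^k\ge\Delta+(\log\Delta)^5\ge n+4s^4$, and $h$ moves at least half of all subsets.

Now let $H_0\ne1$. Lemma \ref{lem:count} gives $|\mathcal S|\ge2^{0.6m}$, which is enough. Replacing $h$ by a power, assume that it has prime order modulo $H_0$. If $\langle H_0,h\rangle$ has motion at least $m/4$, then it has at least $2^{0.15m}\ge s^5$ regular orbits by Lemma \ref{lem:count}. Each of them splits into members of $\mathcal S$ which are moved by $h$.

Otherwise some $g\in\langle H_0,h\rangle\setminus H_0$ moves fewer than $m/4$ points. Its commutators with $H_0$ lie in $H_0$ and move fewer than $m$ points, so they are trivial. Thus $H_0$ acts faithfully on $R_1\setminus\supp g$, with motion at least $3m/4$, and has at least $s^5$ regular orbits there. Adding one point of $\supp g$ to a set from each of these orbits gives distinct members of $\mathcal S$. They are moved by $g$, and hence by $h$. This proves \eqref{eq:types}.

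Since $|H|\le2^{s^2}$, we can use \eqref{eq:types} to choose greedily $4s^2$ disjoint subsets of $\mathcal S$, each of size at most $s^2$ and with trivial pointwise stabiliser in $H/H_0$. Extend their union to a set $\mathcal S_0$ of size $4s^4\le n$. Take a uniformly random subset of $\mathcal S_0$, and complete it to size $n$ by an initial segment of a fixed ordering of $\mathcal S\setminus\mathcal S_0$. By \ref{o:random}, the result has a non-trivial stabiliser in $H/H_0$ with probability at most $2^{s^2}(4s^4+1)2^{-2s^2}<1/2$.

So at least $2^{4s^4-1}/|H|\ge2^m$ inequivalent $n$-subsets of $\mathcal S$ have trivial stabiliser. For each of them, colour $R_1,\dots,R_n$ by sets from its $n$ members. As the $h_i$ are congruent modulo $H_0$, these colourings lie in distinct regular orbits of $\Gamma^Y$.

For each orbit of classes, pass to the frame subgroup and use these $2^m$ regular orbits as labels. In the frame subgroup, the stabiliser of a class fixes its vertices. So Lemma \ref{lem:pin} with $d=2^{m-1}$ provides a labelling which fixes every class, and hence every vertex in it.
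\end{proof}

We can now prove the main theorem, which we restate for convenience.

\begingroup
\def\thethm{\ref{thm:main}}
\begin{thm}
There is $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$. If $G$ is a finite or infinite connected graph with maximum degree at most $\Delta$ and motion at least $m$, where $2^{\lceil m/2\rceil}\ge\Delta+(\log\Delta)^5$, then $D(G)\le2$.
\end{thm}
\addtocounter{thm}{-1}
\endgroup

\begin{proof}
Colour $U$ by Lemma \ref{lem:fans}. The group $\Gamma_{(U)}$, acting on the remaining vertices, satisfies the hypotheses of Proposition \ref{prop:reduction}. Indeed, a family as in \ref{h:fan} would be a fan by Lemma \ref{lem:swap}, and each of its branches would meet $U$. We obtain $L$, the cells and the demands. It remains to make sure that no automorphism can hide inside the sparse parts of the cells which are used for other purposes.

\medskip\noindent\emph{Witnesses.}
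Let $g\ne1$ be an automorphism which fixes every cell setwise and fixes all other vertices. \emph{Link} distinct cells $x$ and $y$ if some $v\in y$ is adjacent to exactly one of $u$ and $gu$ for some $u\in x$. In this case $g$ moves $u$ and $v$. The relation is symmetric, because it says that acting by $g$ on just one of the two cells does not preserve the edges between them. It divides the cells on which $g$ acts non-trivially into components. The restriction of $g$ to a component extends by the identity to an automorphism. So each component has at least $\ell_0=\lceil m/B\rceil$ cells.

If $x\cap\supp g$ lies in one atom of size at most $b$, then the \emph{trace} of $g$ on $x$ is that atom. Otherwise the trace is the permutation $g|_x$. The \emph{support} of the trace is the atom, or the support of the permutation, respectively. A cell has at most $2B!$ possible traces.

Explore a component from one of its cells, as follows. Keep the visited cells in a list, with a pointer at the first one. If the current cell $x$ is linked to no unvisited cell, advance the pointer. Otherwise visit the cell of a vertex $v$ which shows such a link, and record its trace. If the trace on $x$ is a permutation, let $v$ be the first suitable vertex in a fixed enumeration. If the trace is an atom, first record a suitable pair $(u,gu)$ in at most $b^2$ ways, and let $v$ be the first suitable vertex for this pair. In both cases $v$ is determined by the record and lies in the support of the new trace.

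A \emph{witness} is one of the following sets of cells together with their traces, for any $g$. It is either a finite component, or the first $\ell_0+i$ cells visited in an infinite component when starting from the $i$-th cell of a fixed enumeration. Every $g$ has a witness.

Let $\psi\ge0$ be a function on traces such that, for every vertex $v$,
\begin{equation}\label{eq:psi}
\sum_{\tau:\,v\in\supp\tau}\psi(\tau)\le\frac1{8b^2}.
\end{equation}
An exploration of $\ell$ cells has at most $4^\ell$ patterns of visits and advances. So the sum of $\prod\psi(\tau)$ over such explorations from a given cell is at most $B(4b^2)^\ell(8b^2)^{-\ell}=B2^{-\ell}$. A finite component can be explored from any of its cells, and all witnesses of the second kind together contribute at most $B2^{-\ell_0}$. Therefore every cell $x$ satisfies
\begin{equation}\label{eq:witness}
\sum_{\text{witnesses }\omega\ni x}\ \prod_{\tau\in\omega}\psi(\tau)\le4B\,2^{-\ell_0}.
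\end{equation}

\medskip\noindent\emph{The selection.}
Take the random selection. Call a trace \emph{hidden} if its support is covered by selected atoms, and \emph{exposed} otherwise. Let $\lambda=\eps/(2B!)$, and define $\eta>0$ by $\lambda^{-\eta}=2$. By Markov's inequality, a witness with $\ell$ cells has fewer than $\eta\ell$ exposed traces with probability at most
\[
2^\ell\prod_\tau\bigl(\Pr(\tau\text{ is hidden})+\lambda\bigr).
\]
For each vertex $v$, the expected number of hidden traces whose support contains $v$ is at most $\eps$. For small cells this holds because a hidden trace is the selected atom. For large cells the expectation is at most $(q/Q)(1+(qb)!)\le\eps$. Thus $\psi(\tau)=4(\Pr(\tau\text{ is hidden})+\lambda)$ satisfies \eqref{eq:psi}, as $8\eps=1/(8b^2)$.

Apply Lemma \ref{lem:lll} with $\gamma=\eps/400$, using $e^\gamma\le2$, inequality \eqref{eq:witness} and Proposition \ref{prop:reduction}\ref{c:demand}. We obtain a selection which meets all demands and in which every witness with $\ell$ cells has at least $\eta\ell$ exposed traces. Fix it, together with $M$ and a member of $\mathcal Y$, and let $L_1$ be the stabiliser of $M$ in $L$.

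\medskip\noindent\emph{The tasks.}
Apply Lemma \ref{lem:tasks} to $L_1$ with $E=\bigcup M$. Every non-trivial element of $L_1$ is active on at least $\ell_1=\lceil\eta\ell_0\rceil$ cells. So each task has at least $\ell_1$ cells, and we keep exactly $\ell_1$ of them. Let $r=B^2$, and choose $\theta>0$ with $8B!\,\theta^{\eta/2}\le1/(8b^2)$. Independently make each cell \emph{special} with probability $\theta$, and in that case give it a uniformly random sparse subset.

Let $\gamma=\theta/2^{B+1}$. The probability that no cell of a given task is coloured as prescribed is at most $e^{-2\gamma\ell_1}$. Next consider a witness with $\ell$ cells. The probability that at most $r$ of its exposed traces lie on non-special cells is at most $2^\ell\theta^{\eta\ell-r}\le(2\theta^{\eta/2})^\ell$. The constant function $\psi=4\theta^{\eta/2}$ satisfies \eqref{eq:psi}. Since $m$ is large,
\[
B^2B!\,e^{-\gamma\ell_1}+4B\,2^{-\ell_0}\le\gamma/2 .
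\]
By Lemma \ref{lem:lll}, some outcome avoids all of these events.

\medskip\noindent\emph{The colouring.}
Let $L_2\le L_1$ be the stabiliser of the colourings of the special cells, and add these cells to $E$. Then $L_2$ is solvable of derived length at most $r$, and each of its non-trivial elements is active on more than $r$ cells. Colour the remaining cells by Lemma \ref{lem:greedy}, the atoms of $M$ black, and $W$ by the chosen member of $\mathcal Y$.

An automorphism preserving the whole colouring fixes $U$ pointwise. The colouring outside $U$ is valid, so this automorphism lies in $L$. It preserves $M$ and the colours of every cell, so it lies in $L_2$. By Lemma \ref{lem:greedy} it is the identity.
\end{proof}

\section{Lower bounds}

It remains to deduce the bounds on $f$ stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor:f}]
Let $k=\lceil\log\Delta\rceil$. By Theorem \ref{thm:main}, $f(\Delta)\le2k+1$ for large $\Delta$, and $f(\Delta)\le2k-1$ if moreover $\Delta+(\log\Delta)^5\le2^k$.

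Attach $\Delta$ pendant paths with $k-1$ vertices each to a new vertex. This tree has motion $2k-2$. Since $2^{k-1}<\Delta$, every $2$-colouring agrees on two of the paths. Hence $f(\Delta)\ge2k-1$.

Finally, let $\Delta=2^k$ with $k\ge3$. Take $\Delta$ disjoint paths with $k$ vertices each. Turn their first vertices into a clique, and likewise their last vertices. The resulting graph has maximum degree $\Delta$ and motion $2k$. A distinguishing $2$-colouring must colour the paths differently, so it uses each of the $2^k$ patterns exactly once. It is then preserved by the automorphism which reverses all paths and sends each to the path carrying the reversed pattern. Hence $f(2^k)\ge2k+1$.
\end{proof}

\end{document}
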